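\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frake}{\mathfrak e}
\newcommand{\bs}{\backslash}
\newcommand{\kzxz}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\right)}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\PSl}{\operatorname{PSL}}
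\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[The Serre--Stark theorem for meromorphic modular forms]{The Serre--Stark theorem for meromorphic modular forms and interpolation in weight $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a meromorphic modular form of weight $1/2$ for a congruence
subgroup of index $\mu$ is a linear combination of unary theta series as
soon as it has at most $\mu/7000$ poles. It follows that cusp forms of
weight $3/2$ can be prescribed at any $\mu/7000$ points of the modular
curve. We apply this to the Weil representation of an arbitrary
discriminant form of odd signature and to its Hecke operators.
\end{abstract}

\maketitle

\section{Introduction}

Which poles can a modular form have? This question is basic for the
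singular theta lifts of Borcherds \cite{Bo1}, whose input is a modular
form with poles. By Serre duality, the possible poles in weight $k$
correspond to the linear relations among the values and the Fourier
coefficients of cusp forms of weight $2-k$, see e.g.~\cite{Bo2}.

To study the coefficients of modular forms for the Weil representation,
Bruinier and Stein \cite{BS} defined Hecke operators for every
discriminant form. In half-integral weight, as in Shimura's theory
\cite{Sh}, these operators only connect coefficients whose indices lie in
the same square class. So they give no direct information on relations
across square classes, or among the values at given points. In this paper
we show that in weight $3/2$ every such relation is long: the number of
its terms, counted with multiplicity, is at least a fixed proportion of
the index of the group. Hecke theory enters through the Shimura
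correspondence for Maass forms.

The result is most easily stated in the dual weight $1/2$. Let
$\Gamma\subset\Gamma_0(4)$ be a congruence subgroup, let $\mu$ be the
index of its image in $\PSl_2(\Z)$, and let $X$ be the compact modular
curve of $\Gamma$. For a meromorphic modular form $f\neq 0$ for $\Gamma$
we consider the density of poles
\[
\delta(f)=\frac{1}{\mu}\sum_{P\in X}\max(0,-\ord_P f).
\]
The theorem of Serre and Stark \cite{SS} says that a form of weight $1/2$
with $\delta(f)=0$ is a linear combination of unary theta series. Our main
result, Theorem \ref{thm:main}, is that \emph{the same conclusion holds
whenever}
\[
\delta(f)\leq \frac{1}{7000}.
\]
There is no condition on the level, on the congruence character, or on the
position and the orders of the poles. Apart from the value of the
constant, the bound is best possible. There is a form with
$0<\delta(f)\leq 1/360$, see Example \ref{ex:360}.

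This settles in which weights $k\in\frac12\Z$ the non-zero values of
$\delta$ are bounded away from $0$. For $k<0$ the valence formula gives
$\delta(f)\geq |k|/12$. For $k=0$ the assertion is the linear lower bound
for the gonality of modular curves, due to Zograf \cite{Zo} and Abramovich
\cite{Ab}. For every $k\geq 1$ it is false, since there are forms with a
single pole on groups of arbitrarily large index (Example
\ref{ex:weightone}). In weight $1/2$ it is false for non-congruence
subgroups (Example \ref{ex:noncong}).

By duality, \emph{every effective divisor of degree at most $\mu/7000$ on
$X$ imposes independent conditions on the cusp forms of weight $3/2$}, see
Theorem \ref{thm:interpol}. In other words, the corresponding linear system
is very ample to an order which is linear in the genus. For $\Gamma_0(N)$
with $N$ large, its degree is only about three quarters of the canonical
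degree, so that the degree alone does not even exclude base points.
Dimension formulas, such as those used in \cite{BEF}, show that there are
many cusp forms of weight $3/2$, but not which conditions on them are
independent. We are not aware of an earlier bound of linear size for
arbitrary divisors in this weight.

The gonality bound rests on the inequality of Hersch, Yang--Yau, and
Li--Yau (see \cite{He}, \cite{YY}, \cite{LY}). There one views a
meromorphic function as a map to the sphere, moves its center of mass to
the origin, and uses the coordinates as test functions for the Laplacian.
We take over the test functions and the use of a fixed point theorem. In
weight $1/2$, however, the curvature of the line bundle contributes terms
which do not depend on the number of poles and which outweigh the spectral
gap. Two changes overcome this. We place the center of mass close to a pole
of the sphere, and we combine the spectral gaps of two different operators,
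namely the Laplacians in weight $1/2$ and in weight $0$ (see Remark
\ref{rem:why}). The gap in weight $1/2$ goes back to Sarnak \cite{Sa}. We
use both gaps with the constant of Kim and Sarnak \cite{KS}.

Because the constant is absolute, the result carries over to vector valued
modular forms without any loss. For every discriminant form $A$ of odd
signature, the coefficients $c(\lambda,n)$ with $n\leq 1/7000$ of cusp
forms of weight $3/2$ and type $\rho_A$ satisfy no relation other than the
symmetry under $\lambda\mapsto-\lambda$ (Theorem \ref{thm:vector}). In
Section \ref{sect:hecke} we draw some consequences for the Hecke operators
of \cite{BS} and their eigenforms.

We have not determined the optimal constant, which lies between $1/7000$
and $1/360$. It would be interesting to know it, and to know whether the
theorem has an analogue in positive characteristic.

\section{Half-integral weight and the spectral gap}
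\label{sect:2}

This section fixes the notation and states the known results that we use.
We write $\tau=x+iy$ for the variable in the upper half plane $\H$, and put
$e(z)=e^{2\pi i z}$. Let $\theta(\tau)=\sum_{n\in\Z}e(n^2\tau)$, and let
$j(\gamma,\tau)=\theta(\gamma\tau)/\theta(\tau)$ for
$\gamma=\kzxz{a}{b}{c}{d}\in\Gamma_0(4)$. Then
$j(\gamma,\tau)^4=(c\tau+d)^2$.

Let $\Gamma\subset\Gamma_0(4)$ be a subgroup of finite index, and let
$\chi$ be a character of $\Gamma$ of finite order, with $\chi(-1)=1$ if
$-1\in\Gamma$. We call $(\Gamma,\chi)$ a \emph{congruence pair} if the
kernel of $\chi$ contains a principal congruence subgroup $\Gamma(N)$. The
image of $\Gamma$ in $\PSl_2(\Z)$ acts freely on $\H$. We denote its index
by $\mu$, and the compactification of $\Gamma\bs\H$ by $X$.

Let $k\in\frac12\Z$. A function $f$ on $\H$ has weight $k$ for
$(\Gamma,\chi)$ if
\[
f(\gamma\tau)=\chi(\gamma)j(\gamma,\tau)^{2k}f(\tau),\qquad
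\gamma\in\Gamma.
\]
In this case $|f|^2y^k$ is $\Gamma$-invariant. We say that $f$ is a
meromorphic modular form if, in addition, it is meromorphic on $\H$ and at
the cusps. Let $P=\sigma\infty$ be a cusp, where
$\sigma=\kzxz{a}{b}{c}{d}\in\Sl_2(\Z)$, and let $h$ be its width in
$\PSl_2(\Z)$. For large $y$ we then have
\begin{align}
\label{eq:cusp}
(c\tau+d)^{-k}f(\sigma\tau)=
\sum_{\substack{n\in\Z+\alpha_P\\ n\gg-\infty}} a_P(n)\,e(n\tau/h),
\end{align}
where $\alpha_P\in\Q$ only depends on $P$, $k$, and $(\Gamma,\chi)$. We let
$\ord_Pf$ be the least $n$ with $a_P(n)\neq0$. At the other points of $X$
the order has its usual meaning.

\begin{definition}
The \emph{density of poles} of a meromorphic modular form $f\neq 0$ is
\[
\delta(f)=\frac{1}{\mu}\sum_{P\in X}\max(0,-\ord_P f).
\]
\end{definition}

This number does not change when $\Gamma$ is replaced by a subgroup of
finite index. It vanishes if and only if $f$ lies in the space
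$M_k(\Gamma,\chi)$ of holomorphic modular forms. We write
$S_k(\Gamma,\chi)$ for the space of cusp forms.

A \emph{unary theta series} is a series
$\sum_{n\in\Z}\psi(n)e(tn^2\tau)$ with $t\in\Q_{>0}$ and a periodic
function $\psi$ on $\Z$. It is a holomorphic modular form of weight $1/2$
for some $\Gamma(N)$.

\begin{theorem}
\label{thm:ss}
(See \cite{SS}.) For a congruence pair $(\Gamma,\chi)$, every element of
$M_{1/2}(\Gamma,\chi)$ is a linear combination of unary theta series.
\hfill$\square$
\end{theorem}

Let $\calM_{k,\chi}$ be the line bundle on $X$ whose local sections are the
holomorphic functions of weight $k$ for $(\Gamma,\chi)$ of order $\geq0$ at
the cusps. Requiring order $>0$ at the cusps defines a line bundle
$\calS_{k,\chi}$. The spaces of global sections are $M_k(\Gamma,\chi)$ and
$S_k(\Gamma,\chi)$. We need the following form of Serre duality
(cf.~\cite{Bo2}).

\begin{lemma}
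\label{lem:dual}
Put $\calM=\calM_{k,\bar\chi}$ and $\calS=\calS_{2-k,\chi}$. For every
effective divisor $E$ on $X$ we have
\[
\big(h^0(\calM(E))-h^0(\calM)\big)+\big(h^0(\calS)-h^0(\calS(-E))\big)
=\deg E.
\]
\end{lemma}

\begin{proof}
At a cusp, a local generator of $\calM$ has order in $[0,1)$, and a local
generator of $\calS$ has order in $(0,1]$. Their product has weight $2$ and
trivial character. So its order is an integer, which must be $1$. Hence
$f\otimes g\mapsto fg\,d\tau$ is an isomorphism
$\calM\otimes\calS\cong\Omega^1_X$. Now subtract the Riemann--Roch formulas
for $\calM(E)$ and $\calM$.
\end{proof}

We turn to the spectral theory. The area of $\Gamma\bs\H$ is $\pi\mu/3$.
For a $\Gamma$-invariant function $w$ we denote its mean value by
\[
\int w=\frac{3}{\pi\mu}\int_{\Gamma\bs\H}w\,\frac{dx\,dy}{y^2}.
\]
The gradient $\nabla$ and the Laplacian
$\Delta=y^2(\partial_x^2+\partial_y^2)$ refer to the hyperbolic metric. For
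functions $u,v$ of weight $1/2$ we put $(u,v)=\int u\bar v\,y^{1/2}$ and
$\|u\|^2=(u,u)$. A holomorphic function of weight $1/2$ has finite norm if
and only if it belongs to $M_{1/2}(\Gamma,\chi)$. We write $\pr$ for the
orthogonal projection to this space. Finally, we put
\[
Lu=2y\frac{\partial u}{\partial\bar\tau},\qquad
\|Lu\|^2=\int|Lu|^2y^{1/2},
\]
the last integrand being $\Gamma$-invariant. Throughout we let
\[
\kappa=\frac14-\left(\frac{7}{64}\right)^2=\frac{975}{4096}.
\]

\begin{proposition}
\label{prop:gap}
Let $(\Gamma,\chi)$ be a congruence pair.
\begin{enumerate}
\item[(i)] (See \cite{KS}.) Let $w$ be a smooth $\Gamma$-invariant function
such that $w$ and $\nabla w$ are square integrable. If $\int w=0$, then
$\int|\nabla w|^2\geq\kappa\int|w|^2$.
\item[(ii)] (See \cite{Sa} and \cite{Bl}, Section 2.) Let $u$ be a smooth
function of weight $1/2$ for $(\Gamma,\chi)$ such that $\|u\|$ and $\|Lu\|$
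are finite. If $\pr u=0$, then $\|Lu\|^2\geq\frac{\kappa}{4}\|u\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is the variational form of the Kim--Sarnak bound. We explain how
(ii) follows from the statement in the literature. Under the map
$u\mapsto y^{1/4}u$, the quadratic form $\|Lu\|^2$ corresponds to the
operator $-\Delta_{1/2}-\frac{3}{16}$, where
$\Delta_{1/2}=\Delta-\frac{i}{2}y\partial_x$. Its kernel corresponds to
$M_{1/2}(\Gamma,\chi)$. The continuous spectrum of $-\Delta_{1/2}$ lies in
$[\frac14,\infty)$, see \cite{Ro}.

Let $\frac14+t^2\neq\frac{3}{16}$ be an eigenvalue of $-\Delta_{1/2}$. For
$\Gamma_0(N)$ with a Dirichlet character, the Shimura correspondence
yields a cuspidal Maass form with spectral parameter $2t$, so that
$|\Im t|\leq 7/128$ (see \cite{Bl}, (2.8)). In general, choose $N$
divisible by $4$ with $\Gamma(N)\subset\ker\chi$. The substitution
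$\tau\mapsto N\tau$ commutes with $\Delta_{1/2}$ and takes functions of
weight $1/2$ for $\Gamma(N)$ to functions of weight $1/2$ for
$\Gamma_1(N^2)$. These decompose according to Dirichlet characters. Hence
the same bound holds for $(\Gamma,\chi)$. Since
$\frac14-(\frac{7}{128})^2-\frac{3}{16}=\frac{\kappa}{4}$, we obtain
\[
\|Lu\|^2\geq\frac{\kappa}{4}\|u-\pr u\|^2
\]
for smooth $u$ of compact support modulo $\Gamma$. The general case follows
on multiplying $u$ by cut-off functions of bounded gradient, which near
the cusps are translates of a fixed function of $\log y$.
\end{proof}

\section{Extending the theorem of Serre and Stark}
\label{sect:3}

We want to replace the hypothesis $\delta(f)=0$ of Theorem \ref{thm:ss} by
an upper bound for $\delta(f)$. One might try to apply the gonality bound
to the modular function $f/\theta$. But $\theta$ has $\mu/24$ zeros, which
is more than the gonality bound can detect. The next two examples show
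that both the weight and the congruence property have to be used.

\begin{example}
\label{ex:weightone}
Let $p$ be an odd prime, let $\Gamma=\Gamma_0(4p)$, and let $\chi=1$. Then
$S_1(\Gamma,1)$ is the space of cusp forms of weight $1$ and level $4p$
with nebentypus $\leg{-4}{\cdot}$. We claim that it vanishes. There is no
such form of level $4$, since its square would be a cusp form of weight $2$
for $\Gamma_0(4)$. The $p$-th coefficient of a newform of level $4p$ would
satisfy $a_p^2=\pm 1/p$ by \cite{Mi}, Theorem 4.6.17, whereas it is an
algebraic integer by \cite{DS}.

Lemma \ref{lem:dual} now shows that for every $P\in\Gamma\bs\H$ there is a
form $f$ of weight $1$ whose only pole is a simple pole at $P$. Since
$\theta$ has no zeros on $\H$, for every $k\geq1$ the form $f\theta^{2k-2}$
has weight $k$ and density of poles $1/(6p+6)$.
\end{example}

\begin{example}
\label{ex:noncong}
The Hauptmodul $t=\eta(4\tau)^8/\eta(\tau)^8$ of $\Gamma_0(4)$ has its zero
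at the cusp $\infty$ and its pole at the cusp $0$. For $n\geq 1$, the
function $\theta t^{-1/n}$ is a meromorphic modular form of weight $1/2$
for $\Gamma_0(4)$, with a character of finite order. Its density of poles
is $1/(6n)$.
\end{example}

\subsection{Two test functions}

Let $g\neq0$ be a meromorphic modular form of weight $1/2$ for
$(\Gamma,\chi)$. We associate to it the functions
\begin{align}
\label{eq:test}
s=s_g=\frac{|g|^2y^{1/2}}{1+|g|^2y^{1/2}},\qquad
u=u_g=\frac{g}{1+|g|^2y^{1/2}}=(1-s)g.
\end{align}
Both are smooth on all of $\H$. In fact, near a pole we have
\[
s=\frac{y^{1/2}}{|1/g|^2+y^{1/2}},\qquad
u=\frac{\overline{1/g}}{|1/g|^2+y^{1/2}}.
\]
The function $s$ is $\Gamma$-invariant with values in $[0,1]$. The function
$u$ has weight $1/2$ for $(\Gamma,\chi)$, and
\begin{align}
\label{eq:unorm}
|u|^2y^{1/2}=s(1-s).
\end{align}
Away from the zeros and poles of $g$ we put $\varphi=\log(|g|^2y^{1/2})$.
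Then
\begin{align}
\label{eq:phi}
\Delta\varphi=-\frac12,\qquad \nabla s=s(1-s)\nabla\varphi.
\end{align}

The following lemma computes the energy of $s$ and $u$ in terms of the
distribution of $s$ and the number of poles. For entire functions,
identities of this kind were found by Carlen \cite{Ca}.

\begin{lemma}
\label{lem:green}
Let $H$ be a real polynomial such that $H(0)=0$ and $H'\geq0$ on $[0,1]$.
Then
\[
\int H'(s)\,s(1-s)|\nabla\varphi|^2=\frac12\int H(s)+12H(1)\,\delta(g).
\]
\end{lemma}

\begin{proof}
Remove from $\Gamma\bs\H$ a Euclidean disc of radius $r$ around each zero
and each pole of $g$. At each cusp, remove the region $y>Y$ in the
coordinate of \eqref{eq:cusp}. Let $\Omega$ be the remaining compact
surface. By \eqref{eq:phi} and Green's formula,
\begin{align}
\label{eq:green}
\int_\Omega H'(s)\,s(1-s)|\nabla\varphi|^2\,\frac{dx\,dy}{y^2}
=\frac12\int_\Omega H(s)\,\frac{dx\,dy}{y^2}
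+\int_{\partial\Omega}H(s)\,\frac{\partial\varphi}{\partial\nu}\,d\ell,
\end{align}
where $\nu$ is the outer normal. The boundary integral is conformally
invariant, so we may compute it in the Euclidean metric.

Consider a point of $\H$ at which $g$ has order $n\neq0$. On the circle
around it we have $\partial\varphi/\partial\nu=-2n/r+O(1)$. As $r\to0$,
the function $s$ tends uniformly to $0$ if $n>0$, and to $1$ if $n<0$.
Hence the contribution of the circle tends to $4\pi H(1)\max(0,-n)$.

Now consider a cusp of width $h$ at which $g$ has order $n$. Its
contribution is $\int_0^hH(s)\,\partial_y\varphi\,dx$, taken at $y=Y$. By
\eqref{eq:cusp}, the derivative $\partial_y\varphi$ tends uniformly to
$-4\pi n/h$ as $Y\to\infty$. Again $s$ tends to $0$ if $n>0$, and to $1$ if
$n<0$. If $n=0$, the contribution tends to $0$, because $H(s)$ is bounded.
So the limit is $4\pi H(1)\max(0,-n)$ in all cases.

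Altogether the boundary integral tends to $4\pi\mu H(1)\delta(g)$. On the
left hand side of \eqref{eq:green} we pass to the limit by monotone
convergence. Dividing by $\pi\mu/3$ gives the assertion.
\end{proof}

\begin{proposition}
\label{prop:energy}
We have
\begin{align}
\label{eq:energyu}
\|Lu\|^2&=\int\frac{s^3}{6}+4\delta(g),\\
\label{eq:energys}
\int|\nabla s|^2&=\int\left(\frac{s^2}{4}-\frac{s^3}{6}\right)+2\delta(g).
\end{align}
In particular, both quantities are finite.
\end{proposition}

\begin{proof}
Away from the zeros and poles, $g$ is holomorphic, and therefore
$Lu=-g\cdot2y\,\partial s/\partial\bar\tau$. Since $s$ is real, we have
$|2y\,\partial s/\partial\bar\tau|=|\nabla s|$. Using \eqref{eq:phi}, we
find
\[
|Lu|^2y^{1/2}=\frac{s}{1-s}|\nabla s|^2=s^2\cdot s(1-s)|\nabla\varphi|^2.
\]
So \eqref{eq:energyu} is Lemma \ref{lem:green} for $H(s)=s^3/3$. Similarly,
$|\nabla s|^2=s(1-s)\cdot s(1-s)|\nabla\varphi|^2$, and \eqref{eq:energys}
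is Lemma \ref{lem:green} for $H(s)=s^2/2-s^3/3$.
\end{proof}

\subsection{Normalizing a meromorphic form}

To apply Proposition \ref{prop:gap}, we have to make $u$ orthogonal to all
holomorphic forms, and we have to control the mean value of $s$. Both can
be achieved without changing the poles.

\begin{lemma}
\label{lem:balance}
Let $f$ be a meromorphic modular form of weight $1/2$ for $(\Gamma,\chi)$
with $\delta(f)>0$, and let $0<a<1$. There are $c>0$ and
$\vartheta\in M_{1/2}(\Gamma,\chi)$ such that $g=cf+\vartheta$ satisfies
\[
\int s_g=a,\qquad \pr u_g=0.
\]
\end{lemma}

\begin{proof}
Put $M=M_{1/2}(\Gamma,\chi)$ and $V=\C f\oplus M$. These spaces have finite
dimension, and the sum is direct because $\delta(f)>0$. Since
$0\leq s_g\leq1$, it follows from \eqref{eq:unorm} and dominated
convergence that $\int s_g$ and $\pr u_g$ depend continuously on $g\in V$.

For $g\neq0$, the function $t\mapsto\int s_{tg}$ increases strictly from
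$0$ to $1$ as $t$ runs through $(0,\infty)$. Hence there is a unique
$t(g)>0$ with $\int s_{t(g)g}=a$. By the strict monotonicity, $t(g)$ is
continuous in $g$. We obtain a continuous map
\[
\Phi:V\setminus\{0\}\longrightarrow M,\qquad \Phi(g)=\pr u_{t(g)g}.
\]
It suffices to find a zero of $\Phi$ of the form $\varepsilon f+\vartheta$
with $\varepsilon>0$ and $\vartheta\in M$. This is trivial if $M=\{0\}$.
Otherwise, for $\vartheta\in M$ with $\|\vartheta\|=1$ we have
\[
(\Phi(\vartheta),\vartheta)=(u_{t(\vartheta)\vartheta},\vartheta)
=\frac{1}{t(\vartheta)}\int s_{t(\vartheta)\vartheta}
=\frac{a}{t(\vartheta)}>0.
\]
The unit sphere of $M$ is compact. So there is an $\varepsilon>0$ such that
\[
\Re\,(\Phi(\varepsilon f+\vartheta),\vartheta)>0\qquad
\text{for all $\vartheta\in M$ with $\|\vartheta\|=1$.}
\]
As $\varepsilon f+\vartheta$ is never $0$, the map
$\vartheta\mapsto\Phi(\varepsilon f+\vartheta)$ is a continuous vector
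field on the closed unit ball of $M$. It points outwards along the
boundary. By Brouwer's theorem it has a zero.
\end{proof}

\subsection{The number of poles}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
Let $(\Gamma,\chi)$ be a congruence pair, and let $f\neq 0$ be a
meromorphic modular form of weight $1/2$ for $(\Gamma,\chi)$. Then either
$f$ is a linear combination of unary theta series, or
\[
\delta(f)\geq\frac{\kappa}{1600}=\frac{39}{262144}>\frac{1}{7000}.
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:ss} we may assume that $\delta=\delta(f)$ is positive.
Choose $g$ as in Lemma \ref{lem:balance} with $a=1/20$, and put $s=s_g$ and
$u=u_g$. Adding a holomorphic form does not change the negative orders.
Hence $\delta(g)=\delta$.

We apply Proposition \ref{prop:gap} (ii) to $u$, and Proposition
\ref{prop:gap} (i) to $s-a$. In view of \eqref{eq:unorm} and Proposition
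\ref{prop:energy}, this gives
\begin{align}
\label{eq:one}
\frac{\kappa}{4}\int s(1-s)&\leq\int\frac{s^3}{6}+4\delta,\\
\label{eq:two}
\kappa\int(s-a)^2&\leq\int\left(\frac{s^2}{4}-\frac{s^3}{6}\right)+2\delta.
\end{align}
Adding twice \eqref{eq:two} to \eqref{eq:one}, we obtain
$8\delta\geq\int Q(s)$, where
\begin{align*}
Q(s)&=\frac{\kappa}{4}s(1-s)+2\kappa\left(s-\frac{1}{20}\right)^2
-\frac{s^2}{2}+\frac{s^3}{6}\\
&=\frac{\kappa}{200}
+s\left(\frac{\kappa}{20}-\frac{2-7\kappa}{4}\,s+\frac{s^2}{6}\right).
\end{align*}
Since $0.238<\kappa<0.25$, the discriminant of the quadratic factor is
\[
\left(\frac{2-7\kappa}{4}\right)^2-\frac{\kappa}{30}
<0.0835^2-0.0079<0.
\]
So this factor is positive, and $Q(s)\geq\kappa/200$ for all $s\geq0$. We
conclude that $8\delta\geq\kappa/200$.
\end{proof}

\begin{remark}
\label{rem:why}
For a modular function the integrals on the right hand sides of
\eqref{eq:one} and \eqref{eq:two} are absent, and both spectral gaps are
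equal to $\kappa$. Taking $a=1/2$ and adding the two inequalities then
gives $\delta\geq\kappa/24$, which is the gonality bound of \cite{Ab} with
the constant of \cite{KS}. In weight $1/2$ the choice $a=1/2$ gives
nothing, because the constant function $s=1/2$ satisfies both inequalities
with $\delta=0$. For small $a$ and $\delta$, inequality \eqref{eq:one}
requires $s$ to be concentrated on a small part of $X$, and this is what
\eqref{eq:two} forbids.
\end{remark}

\begin{example}
\label{ex:360}
For odd integers $m>0$ and $r$ put
\[
\vartheta_{m,r}(\tau)=\sum_{n\in\Z}(-1)^n\,
e\!\left(\frac{(2mn+r)^2}{8m}\,\tau\right).
\]
By Poisson summation, for fixed $m$ the span of these series is stable
under the action of $\Sl_2(\Z)$ in weight $1/2$. Hence each non-zero
$\vartheta_{m,r}$ has order at least $h/(8m)$ at a cusp of width $h$.
Moreover, $\vartheta_{3,1}=\eta$ has no zeros on $\H$ and has order exactly
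$h/24$. We have
\[
\frac{1}{40}+\frac{1}{72}-\frac{1}{24}=-\frac{1}{360}.
\]
So $f=\vartheta_{5,1}\vartheta_{9,1}/\eta$ is a form of weight $1/2$ for a
congruence subgroup, with order at least $-h/360$ at every cusp and with
equality at $\infty$. The widths of the cusps add up to $\mu$. Therefore
$0<\delta(f)\leq1/360$, and the constant in Theorem \ref{thm:main} is
optimal up to a factor of less than $19$.
\end{example}

\section{Interpolation by cusp forms of weight $3/2$}
\label{sect:4}

We now translate Theorem \ref{thm:main} into a statement on cusp forms,
first for scalar valued forms and then for the Weil representation.

\subsection{The scalar valued case}

\begin{theorem}
\label{thm:interpol}
Let $(\Gamma,\chi)$ be a congruence pair, and let $E$ be an effective
divisor on $X$ with $\deg E\leq\mu/7000$. Then the restriction map
\[
S_{3/2}(\Gamma,\chi)\longrightarrow
H^0\big(X,\calS_{3/2,\chi}/\calS_{3/2,\chi}(-E)\big)\cong\C^{\deg E}
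\]
is surjective.
\end{theorem}

\begin{proof}
A non-zero section $f$ of $\calM_{1/2,\bar\chi}(E)$ is a meromorphic
modular form with $\delta(f)\leq\deg E/\mu\leq 1/7000$. By Theorem
\ref{thm:main} it is holomorphic. So the first summand in Lemma
\ref{lem:dual} vanishes for $k=1/2$. The second summand, which is the rank
of the restriction map, is therefore equal to $\deg E$.
\end{proof}

Thus, if $E=\sum_P e_PP$, one can prescribe at the same time the first
$e_P$ Taylor or Fourier coefficients at every point $P$. For instance, let
$4\mid N$, let $\chi$ be any even Dirichlet character modulo $N$, and let
$r\leq N/7000$. Then there is a cusp form of weight $3/2$, level $N$, and
character $\chi$ which takes given values at $r$ given inequivalent points
of $\H$. There is also one whose first $r$ Fourier coefficients are given.

\begin{remark}
Assume that $\mu\geq14000$. Then the theorem for $\deg E=2$ says that
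$S_{3/2}(\Gamma,\chi)$ defines a closed embedding of $X$ into projective
space. The genus $g_X$ of $X$ satisfies $12(g_X-1)\leq\mu$. So any set of
at most $(g_X-1)/600$ points of the image is linearly independent. By
Example \ref{ex:weightone}, there is no such statement in weight $1$.
\end{remark}

\subsection{The vector valued case}

We use the notation of \cite{BS}, Section 2. Let $A$ be a discriminant form
of odd signature and level $N$, with quadratic form
$\lambda\mapsto\lambda^2/2$. Let $\rho_A$ be the Weil representation of the
metaplectic group $\Mp_2(\Z)$ on $\C[A]$. The elements
$T=\left(\kzxz{1}{1}{0}{1},1\right)$ and
$Z=\left(\kzxz{-1}{0}{0}{-1},i\right)$ act on the standard basis by
\[
\rho_A(T)\frake_\lambda=e(\lambda^2/2)\frake_\lambda,\qquad
\rho_A(Z)\frake_\lambda=e(-\sig(A)/4)\frake_{-\lambda}.
\]
We have $4\mid N$, and $\rho_A$ is trivial on the subgroup
$G=\{(\gamma,j(\gamma,\tau));\;\gamma\in\Gamma(N)\}$.

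For $f:\H\to\C[A]$ and $\gamma=(M,\phi)\in\Mp_2(\Z)$ we put
\[
(f\mid\gamma)(\tau)=\phi(\tau)^{-3}\rho_A(\gamma)^{-1}f(M\tau).
\]
The space $S_{3/2,A}$ of cusp forms of type $\rho_A$ consists of the
invariants of this action in $S_{3/2}(\Gamma(N),1)\otimes\C[A]$. We write
the Fourier expansion of $f\in S_{3/2,A}$ as
\[
f(\tau)=\sum_{\lambda\in A}\;
\sum_{\substack{n\in\Z+\lambda^2/2\\ n>0}}
c_f(\lambda,n)e(n\tau)\frake_\lambda.
\]
The invariance under $Z$ means that
$c_f(-\lambda,n)=\epsilon_A c_f(\lambda,n)$, where
$\epsilon_A=(-1)^{(3-\sig(A))/2}$. We consider the set of indices
\[
I_A=\{(\lambda,n);\quad\lambda\in A,\ n\in\Z+\lambda^2/2,\
0<n\leq1/7000\}.
\]
If $2\lambda=0$, then $\lambda^2/2\in\frac14\Z/\Z$. Hence
$\lambda\neq-\lambda$ for all $(\lambda,n)\in I_A$.

\begin{theorem}
\label{thm:vector}
Let $b:I_A\to\C$ be any function with
$b(-\lambda,n)=\epsilon_Ab(\lambda,n)$. Then there is an $f\in S_{3/2,A}$
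such that $c_f(\lambda,n)=b(\lambda,n)$ for all $(\lambda,n)\in I_A$.
\end{theorem}

\begin{proof}
The Fourier polynomial
$B=\sum_{(\lambda,n)\in I_A}b(\lambda,n)e(n\tau)\frake_\lambda$ satisfies
$B\mid T=B\mid Z=B$, and its exponents lie in $\frac1N\Z$. We write
$F\equiv B$ if $F-B$ only has terms $e(n\tau)$ with $n>1/7000$.

Let $\Gamma=\Gamma(N)$. It has $\mu/N$ cusps, all of width $N$. They
correspond to the double cosets $G\bs\Mp_2(\Z)/\langle T,Z\rangle$, for
which we choose representatives $\gamma_P$. At the cusps of $\Gamma_0(4)$,
the function $\theta$ has order $0$, except for order $1/4$ at a cusp of
width $1$. Since $4\mid N$, its orders at the cusps of $\Gamma$ are
integers. So we may take $\alpha_P=0$ in \eqref{eq:cusp}. The divisor
\[
E=\lfloor N/7000\rfloor\sum_{\text{$P$ cusp}}P
\]
has degree at most $\mu/7000$. Applying Theorem \ref{thm:interpol} to each
component, we find an $F\in S_{3/2}(\Gamma,1)\otimes\C[A]$ such that
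$F\mid\gamma_P\equiv B$ for all $P$.

Now $F$ is invariant under $G$, and $B$ is invariant under $T$ and $Z$.
Consequently, $F\mid\gamma\equiv B$ for all $\gamma\in\Mp_2(\Z)$. The
average of $F\mid\gamma$ over $G\bs\Mp_2(\Z)$ has the required properties.
\end{proof}

\subsection{Hecke operators and eigenforms}
\label{sect:hecke}

For a prime $p\nmid N$, let $T(p^2)^*$ be the Hecke operator on $S_{3/2,A}$
defined in \cite{BS}. According to \cite{BS}, Theorem 4.10, the coefficient
of index $(\lambda,n)$ of $f\mid T(p^2)^*$ is
\begin{align}
\label{eq:hecke}
c_f(p\lambda,p^2n)\pm\leg{-n}{p}c_f(\lambda,n)+p\,c_f(\lambda/p,n/p^2),
\end{align}
with a sign depending only on $p$ and $A$. By \cite{BS}, Theorem 4.12,
these operators commute and are self-adjoint. Hence $S_{3/2,A}$ has a basis
of common eigenforms. For $m=\prod_pp^{v_p}$ coprime to $N$ we put
$T_m=\prod_p(T(p^2)^*)^{v_p}$.

\begin{corollary}
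\label{cor:hecke}
Let $A$ be a discriminant form of odd signature and level $N$.
\begin{enumerate}
\item[(i)] Let $(\lambda,n)\in I_A$. The linear forms
$f\mapsto c_{f\mid T_m}(\lambda,n)$, for $(m,N)=1$ and
$m^2n\leq1/7000$, are linearly independent on $S_{3/2,A}$. In particular,
so are the corresponding operators $T_m$.
\item[(ii)] Fix a basis of common eigenforms of $S_{3/2,A}$. One can assign
to the elements $(\pm\lambda,n)$ of $I_A/\{\pm1\}$ pairwise different
members $f$ of this basis in such a way that $c_f(\lambda,n)\neq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{eq:hecke}, the difference
$c_{f\mid T_m}(\lambda,n)-c_f(m\lambda,m^2n)$ is a linear combination of
coefficients $c_f(\lambda',n')$ with $n'<m^2n$. Suppose that there is a
non-trivial relation, and let $m$ be the largest index which occurs in it.
Theorem \ref{thm:vector} gives an $f$ such that $c_f(m\lambda,m^2n)=1$ and
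$c_f(\lambda',n')=0$ whenever $n'<m^2n$. This form violates the relation,
which proves (i).

By Theorem \ref{thm:vector}, the matrix $(c_f(\lambda,n))$, with rows
indexed by the basis and columns indexed by representatives for
$I_A/\{\pm1\}$, has linearly independent columns. A non-zero term in the
expansion of a non-zero maximal minor gives the assignment in (ii).
\end{proof}

\begin{remark}
Let $\ell$ be a prime, and let $A$ be the discriminant form of the lattice
$\Z$ with the quadratic form $x\mapsto-\ell x^2$. Then $S_{3/2,A}$ is the
space of Jacobi cusp forms of weight $2$ and index $\ell$, with its usual
Hecke operators (see \cite{BS}, Remark 4.11). By \cite{SZ}, its eigenforms
correspond bijectively, up to scalars, to the newforms $F$ of weight $2$
for $\Gamma_0(\ell)$ with odd functional equation. Let $D<0$ be a
fundamental discriminant which is coprime to $\ell$ and a square modulo
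$4\ell$. By \cite{GKZ}, Section II.4, the coefficient with $n=|D|/(4\ell)$
is non-zero if and only if $L(F\otimes\chi_D,1)\neq0$. So Corollary
\ref{cor:hecke} provides pairwise different newforms $F_D$ with
$L(F_D\otimes\chi_D,1)\neq0$, one for every such $D$ with
$|D|\leq\ell/1750$.
\end{remark}

\end{document}
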